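\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb,mathtools,mathrsfs}
\usepackage[hidelinks]{hyperref}
\calclayout

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand\R{\mathbb R}
\newcommand\T{\mathbb T}
\newcommand\sB{\mathsf B}
\newcommand\sH{\mathsf H}
\newcommand\sa{\mathsf a}
\newcommand\sd{\mathsf d}
\newcommand\cP{\mathcal P}
\newcommand\cQ{\mathcal Q}
\newcommand\cS{\mathcal S}
\newcommand\cM{\mathcal M}
\newcommand\cL{\mathcal L}
\newcommand\cT{\mathcal T}
\newcommand\cG{\mathcal G}
\newcommand\cK{\mathcal K}
\newcommand\cE{\mathcal E}
\newcommand\sA{\mathscr A}
\newcommand\bP{\mathbf P}
\newcommand\id{\mathrm{id}}
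\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\re}{Re}

\title[Stability of non-uniform magnetic fields]{Maximal $L^1$ regularity and global stability of non-uniform magnetic fields and current sheets for viscous non-resistive MHD equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the three-dimensional incompressible viscous MHD equations without resistivity near the equilibria with magnetic field $b(x_1,x_2)e_3$ and density $\varrho(x_1,x_2)$. The functions $|b|$ and $\varrho$ are bounded above and below, but their fluctuations may be arbitrarily large and they may jump, so that current sheets and flux tubes are included. For small flux-preserving perturbations in critical Besov spaces, we construct a unique global solution whose velocity gradient is in $L^1_tL^\infty_x$. In the whole space the solution returns to the equilibrium. On the torus, with no symmetry imposed, it relaxes to a rearrangement of the equilibrium. The proof factors the linearized operator, up to a lower order term, into a heat operator built on a variable-density Stokes operator and a relaxation operator built on the inverse of a second one, whose ``density'' is $b^2$. Maximal $L^1$ regularity for both factors comes from H.~Xu's idea of characterizing Besov norms through such operators.
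\end{abstract}

\maketitle

\section{Introduction}

In a perfectly conducting fluid the magnetic field is stretched by the flow and is never smoothed. Whether an equilibrium survives a small disturbance therefore depends on the total strain that the fluid undergoes over all times. We estimate this quantity for the viscous non-resistive MHD equations
\begin{equation}\label{MHD}
\left\{\begin{aligned}
&\partial_t\rho+\divg(\rho u)=0,\\
&\partial_t(\rho u)+\divg(\rho u\otimes u-B\otimes B)-\Delta u+\nabla P=0,\\
&\partial_tB+\divg(B\otimes u-u\otimes B)=0,\\
&\divg u=\divg B=0,\qquad(\rho,u,B)|_{t=0}=(\rho_0,u_0,B_0),
\end{aligned}\right.
\end{equation}
posed in $\Omega=\R^3$ or $\Omega=\T^3$, where $\T=\R/2\pi\mathbb Z$. The unknowns are the density $\rho$, the velocity $u$, the magnetic field $B$ and the total pressure $P$. The homogeneous system is the case $\rho\equiv1$. We write $x=(x_h,x_3)$ with $x_h\in\Sigma$, where $\Sigma=\R^2$ or $\T^2$.

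Any two bounded functions $\varrho>0$ and $b$ on $\Sigma$ give an equilibrium
\begin{equation}\label{equilibrium}
(\rho,u,B,P)=\big(\varrho(x_h),0,b(x_h)e_3,0\big).
\end{equation}
Magnetic shear layers, straight flux tubes and $\theta$-pinches are of this form. If $b$ jumps across a curve, the vertical surface over that curve is a current sheet. In the whole paper we assume that, for some $m\in(0,1)$, $\sigma\in(0,1/2)$ and $M>0$,
\begin{equation}\label{hyp}
m\le\varrho,\,b^2\le\frac1m\quad\text{and}\quad\|\varrho f\|_{H^\sigma(\Sigma)}+\|b^2f\|_{H^\sigma(\Sigma)}\le M\|f\|_{H^\sigma(\Sigma)}\ \text{ for all }f.
\end{equation}
The second condition is mild because $\sigma$ can be as small as we like. The multipliers of $H^\sigma$ form an algebra which contains the bounded H\"older functions of exponent larger than $\sigma$, and the characteristic functions of half-planes and of bounded Lipschitz domains (see \cite{Strichartz,Triebel}).

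Our aim is the estimate
\begin{equation}\label{goal}
\int_0^\infty\|\nabla u(t)\|_{L^\infty}\,dt\ll1
\end{equation}
for solutions that start near \eqref{equilibrium}, with no restriction on $m$ and $M$. Already for $b=\varrho=1$ the damping is weak: a perturbation of $B$ with large horizontal frequency $\xi$ and vertical frequency $k$ relaxes at the rate $k^2/(|\xi|^2+k^2)$. The known remedies are to use the explicit symbol of the linearized operator, or to trade many derivatives for decay in time. The first is not available when $b$ varies, and the second is not available when $b$ jumps.

Let us recall what is known. Moffatt \cite{Moffatt} proposed \eqref{MHD} as a mechanism by which a field relaxes to an equilibrium with the same topology, and argued that the end states generally contain current sheets. Local existence for continuous fields was proved in \cite{FMRR,CMRR}. The global theory near a \emph{uniform} field began with Lin, Xu and Zhang \cite{LXZ} in $\R^2$ (see also \cite{RWXZ}) and with Xu and Zhang \cite{XZ} in $\R^3$. Both papers impose an admissibility condition on $B_0$ and work in Lagrangian coordinates. Abidi and Zhang \cite{AZ} dispensed with that condition for compactly supported perturbations, and Deng and Zhang \cite{DZ} studied the decay rates. On $\T^3$, Pan, Zhou and Zhu \cite{PZZ} treated the field $e_3$ for data with a reflection symmetry, and Chen, Zhang and Zhou \cite{CZZ} treated Diophantine constant fields. When the field lines are anchored in no-slip walls, a Poincar\'e inequality along them is available. See \cite{TW} for a uniform field, \cite{Wang} for a uniform field crossing an interface, and \cite{JJ} for smooth stratified compressible equilibria. For current-vortex sheets of ideal MHD, local well-posedness is proved in \cite{SWZ}. For Moffatt's relaxation models without inertia, see \cite{BFV} for a constant field and \cite{MN} for some smooth non-constant ones.

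To our knowledge, the global stability of \eqref{equilibrium} for \eqref{MHD} in $\R^3$ or $\T^3$ has been open when the fluctuation of $|b|$ is not small, even for smooth $b$ and $\rho\equiv1$. We prove it for flux-preserving perturbations. The main tool comes from the paper \cite{Xu} of H.~Xu on the inhomogeneous Navier-Stokes equations. There, Besov norms are characterized by the semigroup of a Stokes operator with variable density, and this yields maximal $L^1$ regularity with no smallness of the coefficient.

\subsection{Main results}

As in the energy principle of \cite{BFKK}, we perturb the equilibrium by displacing the fluid, together with the mass and flux it carries, and by giving it a velocity. Thus we take a $C^1$ diffeomorphism $X_0=\id+Y_0$ of $\Omega$ and assume
\begin{equation}\label{data}
\det\nabla X_0=1,\quad\rho_0\circ X_0=\varrho,\quad B_0\circ X_0=b\,\partial_3X_0,\quad\divg u_0=0.
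\end{equation}
We put $v_0=u_0\circ X_0$. The choice $Y_0=0$ is a perturbation of the velocity alone.

\begin{definition}\label{def}
A distributional solution of \eqref{MHD} on $[0,T]$ is a \emph{strong solution} if $\rho$ and $B$ are bounded, $u\in L^1((0,T);C_b^1)$, and the solution $X$ of
\begin{equation}\label{flow}
\partial_tX=u(t,X),\qquad X|_{t=0}=X_0
\end{equation}
is such that $(X-\id,\nabla(P\circ X))$ belongs to the maximal regularity space $E(T)$ defined in \eqref{ET}. It is \emph{global} if this holds for every $T<\infty$.
\end{definition}

\begin{theorem}\label{main}
Assume \eqref{hyp}. Let $p=1$ if $\Omega=\R^3$ and $p=2$ if $\Omega=\T^3$. There are $\varepsilon_0,C_0>0$, depending only on $m,\sigma,M$, with the following property. If $0<\varepsilon\le\varepsilon_0$ and the data satisfy \eqref{data} and
\begin{equation}\label{small}
\|Y_0\|_{B_{p,1}^{3/p+1}(\Omega)}+\|v_0\|_{B_{p,1}^{3/p-1}(\Omega)}\le\varepsilon,
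\end{equation}
then \eqref{MHD} has a unique global strong solution $(\rho,u,B,\nabla P)$. It satisfies $\rho\circ X=\varrho$, $B\circ X=b\,\partial_3X$, and
\begin{equation}\label{mainest}
\int_0^\infty\|\nabla u(t)\|_{L^\infty}\,dt+\sup_{t\ge0}\big(\|u(t)\|_{L^2}+\|\nabla X(t)-I\|_{L^2\cap L^\infty}\big)\le C_0\varepsilon.
\end{equation}
\end{theorem}

\begin{remark}
A current sheet $S$ of the equilibrium occupies the surface $X(t,S)$ at time $t$. By \eqref{mainest} it is, for all times, the image of $S$ under a $C^1$ diffeomorphism whose gradient is close to $I$. The jumps across $S$ can have any size, and $S$ can have edges and junctions.
\end{remark}

\begin{remark}
We do not treat fields that vanish somewhere, or profiles that are only measurable. In $\R^3$ we also leave aside the perturbations of a uniform field in \cite{AZ} that are not of the form \eqref{data} with a decaying $Y_0$.
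\end{remark}

The second theorem identifies the final state. On the torus we use a Galilean transformation to normalize $\int\rho_0u_0\,dx=0$.

\begin{theorem}\label{asymptotics}
The solution in Theorem \ref{main} satisfies, as $t\to\infty$,
\begin{equation}\label{limit}
\|u(t)\|_{L^2}+\|(B\circ X)(t)-be_3\|_{L^2\cap L^\infty}+\|X(t)-X_\infty\|_{W^{1,\infty}}\to0.
\end{equation}
If $\Omega=\R^3$, then $X_\infty=\id$. If $\Omega=\T^3$, then $X_\infty(y)=(\Phi(y_h),y_3+\psi(y_h))$ with an area-preserving $C^1$ diffeomorphism $\Phi$, and $(\rho,B)(t)$ converges in $L^2$ to the equilibrium $(\varrho\circ\Phi^{-1},(b\circ\Phi^{-1})e_3)$.
\end{theorem}

For smooth data on the torus, condition \eqref{data} can be expressed in terms of the field lines. We say that $B_0$ has \emph{closed field lines} if, after lifting to $\R^3$, the integral curve from $(x_h,0)$ passes through $(x_h,2\pi)$ for every $x_h$.

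\begin{corollary}\label{closed}
Let $\Omega=\T^3$, $\rho_0\equiv1$, and let $b\in C^\infty(\T^2)$ be positive. Suppose that $u_0$ and $B_0$ are divergence free, that $B_0$ has closed field lines, and that $\|u_0\|_{H^1}+\|B_0-be_3\|_{C^4}$ is small enough in terms of $b$. Then Theorems \ref{main} and \ref{asymptotics} apply, with $b$ replaced by a profile $\tilde b$ close to $b$ in $C^1$.
\end{corollary}

\begin{remark}
Since field lines are transported, closedness is necessary for relaxation in the sense of Theorem \ref{asymptotics}. It holds if $B_{0,h}$ is odd and $B_{0,3}$ is even in $x_3$, as in \cite{PZZ}, because the field lines are then graphs of even functions of $x_3$. It also holds for every planar field $(B_{0,1},0,B_{0,3})(x_1,x_3)$ with $B_{0,3}>0$ and $\int B_{0,1}\,dx=0$, because its stream function is monotone in $x_1$ and periodic in $x_3$.
\end{remark}

\subsection{Strategy of the proof}

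\subsubsection{Lagrangian coordinates}
Let $Y=X-\id$, $\bP=P\circ X$, $\sA=\adj(I+\nabla Y)$ and $\beta=b^2$. As in \cite{LXZ,XZ}, the Lorentz force becomes linear in $Y$. We verify in Appendix \ref{app} that \eqref{MHD} is equivalent to
\begin{equation}\label{Lag}
\left\{\begin{aligned}
&\varrho Y_{tt}-\divg(\nabla Y_t\,\sA\sA^T)-\beta\partial_3^2Y+\sA^T\nabla\bP=0,\\
&\det(I+\nabla Y)=1,\qquad(Y,Y_t)|_{t=0}=(Y_0,v_0).
\end{aligned}\right.
\end{equation}
The large coefficients $\varrho$ and $\beta$ now depend on neither $t$ nor $y_3$.

\subsubsection{Maximal regularity for the linearized system}
We write
\[
F(y)=\int\widehat F(y_h,k)e^{iky_3}\,dk,
\]
where $dk$ is the Lebesgue measure on $\R$ or the counting measure on $\mathbb Z$. In the first case we discard $k=0$. For fixed $k$ we let $\nabla=(\nabla_h,ik)$ and $\Delta=\Delta_h-k^2$ act on complex-valued functions on $\Sigma$. The linear problem is
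\begin{equation}\label{lin}
\varrho Z_{tt}-\Delta Z_t+k^2\beta Z+\nabla\pi=f,\quad\divg Z=0,\quad(Z,Z_t)|_{t=0}=(Z_0,Z_1).
\end{equation}

Let $\|\cdot\|$ be the norm of $L^2(\Sigma)$ and $\Lambda=(1-\Delta)^{1/2}$. For $j\ge0$ let $\Delta_j=\mathbf 1_{[2^j,2^{j+1})}(\Lambda)$. We use the $k$-dependent norms
\[
\|f\|_{\sH^s}=\|\Lambda^sf\|,\qquad\|f\|_{\sB^s}=\sum_{j\ge0}2^{js}\|\Delta_jf\|,\qquad\|f\|_*=\|(-\Delta)^{-1/2}f\|,
\]
and the weights
\[
\mu=\min(|k|,1),\qquad\ell=1+|\log\mu|.
\]
For $k=0$ on the torus we agree that $\mu=\ell=1$ and $\|f\|_*=0$. Let $\cQ=\nabla\Delta^{-1}\divg$ and $\cP=I-\cQ$, where $\Delta^{-1}$ is set to zero on the zero mode of $\T^3$. Finally, put
\begin{align*}
\sa(Z)&=\|\nabla Z\|_{L^\infty(\sB^1)}+\|Z_t\|_{L^\infty(\sB^0)}+\|k\nabla Z\|_{L^2(\sB^0)},\\
\sd(Z,\nabla\pi)&=\|\nabla Z_t\|_{L^1(\sB^1)}+\|Z_{tt},k^2Z,\nabla\pi\|_{L^1(\sB^0)}+\|kZ\|_{L^2(\sB^1)}.
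\end{align*}

\begin{theorem}\label{linear}
Assume \eqref{hyp}. Let $\divg Z_0=\divg Z_1=0$ and
\[
D:=\|Z_0\|_{\sB^2}+\|Z_1\|_{\sB^0}+\|\cP(\varrho Z_1)\|_*+\int_0^\infty\big(\|f\|_{\sB^0}+\|f\|_*\big)\,dt<\infty.
\]
Then \eqref{lin} has a unique weak solution with $Z\in C^1([0,\infty);\cP L^2)$, and
\[
\sa(Z)\le C\ell^3\mu^{-3/8}D,\qquad\sd(Z,\nabla\pi)\le C\ell^3\mu^{-1/2}D,
\]
where $C$ depends only on $m,\sigma,M$.
\end{theorem}

For $a\in\{\varrho,\beta\}$, consider the Stokes operator with density $a$,
\[
\cS_a=(\cP a)^{-1}(\mu-\Delta).
\]
Up to a lower order term, the operator in \eqref{lin} is the product
\[
(\partial_t+\cS_\varrho)(\partial_t+k^2\cS_\beta^{-1}).
\]
The unknown $Z_t+k^2\cS_\beta^{-1}Z$ is an analogue of the effective velocity of compressible flows \cite{Haspot}. Following \cite{Xu}, we describe the norm of $\sB^0$ by the dyadic spectral decomposition of $\cS_a$. An operator and its inverse have the same dyadic spectral decomposition. Hence one characterization gives maximal $L^1$ regularity for both factors, although the second factor has no smoothing effect and no spectral gap. The abstract background of such estimates is the theory of Da Prato and Grisvard \cite{DPG,DHMT}.

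The lower order term is handled by energy estimates. For small $k$ it contains weakly damped Alfv\'en waves, and this is the origin of the negative powers of $\mu$. Each forcing term in the nonlinear problem is a convolution in $k$ of a quantity of type $\sa$ with one of type $\sd$. As $\frac38+\frac12<1$, this convolution is bounded, and the loss does not accumulate.

\subsubsection{Elliptic estimates}
The characterization in \cite[Theorem 1.4]{Xu} holds for regularity indices in $(0,2)$. Our cross-section is two-dimensional, so \eqref{goal} calls for the two endpoints $0$ and $2$. We reach them by inverting $\cP a$ on $\sH^s$ for small $s$ of both signs. This is the purpose of the multiplier condition in \eqref{hyp}.

\medskip
\noindent{\bf Organization of the paper:} Section \ref{prelim} collects facts about evolution equations and the spaces $\sB^s$. Theorem \ref{linear} is proved in Section \ref{seclin}. Section \ref{secwp} contains the proofs of Theorem \ref{main} and Corollary \ref{closed}, and Section \ref{seclong} that of Theorem \ref{asymptotics}. The change of coordinates is justified in Appendix \ref{app}.

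\medskip
\noindent{\bf Notations:} Constants denoted by $C$, or implicit in $\lesssim$ and $\simeq$, depend only on $m,\sigma,M$, and never on $k$ or $T$. We use $(\nabla Y)_{ij}=\partial_jY_i$ and $(v\otimes w)_{ij}=v_iw_j$, and the divergence of a matrix is taken row by row. The inner product of $L^2(\Sigma)$ is $\langle\cdot,\cdot\rangle$, and $\langle v,w\rangle_a=\langle av,w\rangle$ has the norm $\|\cdot\|_a$. In $L^r(\sB^s)$ the outer norm is in time, over $(0,\infty)$ unless another interval is specified. The norm of a list is the sum of the norms.

\section{Preliminaries}\label{prelim}

\subsection{Abstract Cauchy problems}\label{ACP}

We use the following standard facts (see \cite{Pazy,Ball,LM}). Let $\cG\ge0$ be self-adjoint on a Hilbert space $H$, and let $g\in L^1_{loc}([0,\infty);H)$. The problem $w_t+\cG w=g$, $w(0)=w_0\in H$, has exactly one weak solution in $C([0,\infty);H)$, namely
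\[
w(t)=e^{-t\cG}w_0+\int_0^te^{-(t-\tau)\cG}g(\tau)\,d\tau.
\]
If $\cK$ is bounded on $H$, the bounded perturbation theorem on $H\times H$ shows that
\[
Z_{tt}+\cG Z_t+\cK Z=g,\qquad(Z,Z_t)|_{t=0}\in H\times H,
\]
has exactly one weak solution in $C^1([0,\infty);H)$, and that Duhamel's formula holds. When $g=0$, one has $\cG^{1/2}Z_t\in L^2_{loc}([0,\infty);H)$, and the equation may be tested with $Z_t$. It may be tested with $Z$ too if $Z(0)\in D(\cG^{1/2})$.

\subsection{Besov spaces at a fixed vertical frequency}

The horizontal frequencies of $\Delta_jf$ lie in a disc of radius $2^{j+1}$. Therefore
\begin{equation}\label{Bernstein}
\|\Delta_jf\|_{L^\infty}\lesssim2^j\|\Delta_jf\|,\qquad\|\Delta_jf\|\lesssim2^j\|f\|_{L^1},\qquad\|f\|_{L^\infty}\lesssim\|f\|_{\sB^1}.
\end{equation}

\begin{lemma}\label{product}
Let the norms of $f$, $g$ and $fg$ be taken at the vertical frequencies $k_1$, $k_2$ and $k_1+k_2$, respectively. Then
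\[
\|fg\|_{\sB^1}\lesssim\|f\|_{\sB^1}\|g\|_{\sB^1},\qquad\|fg\|_{\sB^0}+\|fg\|_{L^1}\lesssim\|f\|_{\sB^1}\|g\|_{\sB^0}.
\]
\end{lemma}
\begin{proof}
By \eqref{Bernstein},
\[
\|\Delta_l(\Delta_jf\,\Delta_ig)\|\lesssim2^{\min(i,j,l)}\|\Delta_jf\|\|\Delta_ig\|.
\]
The function $(1+|\zeta|^2)^{1/2}$ is even and subadditive on $\R^3$, so the left side vanishes unless the two largest of $i,j,l$ differ by at most one. Let $s\in\{0,1\}$. The sum of $2^{ls+\min(i,j,l)}$ over these $l$ is $O(2^{j(s+1)})$ if $|i-j|\le3$, is $O(2^{j+is})$ if $j<i-3$, and is $O(2^{i+js})$ if $i<j-3$. In each case it is $O(2^{j+is})$, which gives the Besov estimates. The $L^1$ estimate is the Cauchy-Schwarz inequality.
\end{proof}

For $r\in\{1,\infty\}$ we introduce the Chemin-Lerner norm
\[
[w]_r=\sum_{j\ge0}\|\Delta_jw\|_{L^r(L^2)}.
\]
Note that $[w]_1=\|w\|_{L^1(\sB^0)}$, that $\|w\|_{L^\infty(\sB^0)}\le[w]_\infty$, and that $[w]_r\lesssim\|w\|_{L^r(\sH^1)}$.

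\begin{lemma}\label{operators}
If an operator $\cK$ on $L^2$ or $\cP L^2$ has norm at most $N$ with respect to both $\sH^\delta$ and $\sH^{-\delta}$ for some $\delta>0$, then it has norm at most $C_\delta N$ with respect to $\sB^0$ and to $[\,\cdot\,]_r$.
\end{lemma}
\begin{proof}
The assumption gives $\|\Delta_j\cK\Delta_iw\|\le C_\delta N2^{-\delta|i-j|}\|\Delta_iw\|$. Sum over $i$ and $j$.
\end{proof}

\begin{lemma}\label{star}
For $a\in\{1,\varrho,\beta\}$ and $\cK\in\{I,\cP,\cQ\}$,
\[
\|a\cK f\|_*\lesssim\mu^{-1/50}\big(\|f\|_{L^1}+\|f\|\big).
\]
\end{lemma}
\begin{proof}
This is clear if $k=0$ or $|k|\ge1$, so we may assume $\Sigma=\R^2$. For $k\ne0$ we have $\mu\|\phi\|\le\|\nabla\phi\|$, and the Gagliardo-Nirenberg inequality gives
\begin{equation}\label{GN}
\|\phi\|_{L^{100}}\lesssim\|\phi\|^{1/50}\|\nabla_h\phi\|^{49/50}\lesssim\mu^{-1/50}\|\nabla\phi\|.
\end{equation}
By duality, $\|g\|_*\lesssim\mu^{-1/50}\|g\|_{L^q}$ with $q=100/99$. By Mikhlin's theorem, $\cP$ and $\cQ$ are bounded on $L^q(\R^2)$ uniformly in $k$.
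\end{proof}

\begin{lemma}\label{datalemma}
Under \eqref{small}, the function
\[
n_0(k)=\|\widehat Y_0(k)\|_{\sB^2}+\|\widehat v_0(k)\|_{\sB^0}+\|\widehat v_0(k)\|_{L^1(\Sigma)}
\]
satisfies $\|n_0\|_{L^1\cap L^\infty(dk)}\lesssim\varepsilon$.
\end{lemma}
\begin{proof}
Let $F_j$, $j\ge0$, be the smooth inhomogeneous Littlewood-Paley pieces of a function on $\Omega$. Then $\widehat F_j(k)=0$ for $|k|>C2^j$, and $\|\widehat F_j(k)\|_{\sB^s}\lesssim2^{js}\|\widehat F_j(k)\|$. On $\R^3$ we have $\|\widehat F_j(k)\|_{L^1}\lesssim\|F_j\|_{L^1}$ and $\|\widehat F_j(k)\|\lesssim2^j\|F_j\|_{L^1}$, and integration in $k$ costs one more factor $2^j$. On $\T^3$ we have $\sum_k\|\widehat F_j(k)\|\lesssim2^{j/2}\|F_j\|_{L^2}$, the sum over $k$ dominates the supremum, and $L^2(\Sigma)\subset L^1(\Sigma)$. In both cases it remains to sum over $j$.
\end{proof}

\section{Maximal $L^1$ regularity for the linearized system}\label{seclin}

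In this section $k$ is fixed and $a\in\{\varrho,\beta\}$.

\subsection{Stokes operators}

On $\cP L^2$ we define
\[
\cM_aw=\cP(aw),\qquad\cL=\mu-\Delta,\qquad\cS_a=\cM_a^{-1}\cL,\qquad D(\cS_a)=\cP\sH^2.
\]
Here $\cM_a$ is invertible because $m\le\cM_a\le m^{-1}$. We have $\langle\cS_av,w\rangle_a=\langle\cL v,w\rangle$, and $\cS_a$ is onto. Hence $\cS_a$ is self-adjoint for $\langle\cdot,\cdot\rangle_a$, with spectrum in $[m\mu,\infty)$.

The operator $-\cM_\varrho^{-1}\Delta=\cS_\varrho-\mu\cM_\varrho^{-1}$ is self-adjoint and nonnegative for $\langle\cdot,\cdot\rangle_\varrho$. System \eqref{lin} is equivalent to
\begin{equation}\label{projected}
\cM_\varrho Z_{tt}-\Delta Z_t+k^2\cM_\beta Z=\cP f,\qquad\nabla\pi=\cQ(f-\varrho Z_{tt}-k^2\beta Z).
\end{equation}
Thus the existence and uniqueness in Theorem \ref{linear} follow from Subsection \ref{ACP}.

\subsection{Elliptic estimates}

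The next lemma is a Meyers-type perturbation argument in the Sobolev scale, as in \cite{Jochmann,BGL}.

\begin{lemma}\label{elliptic}
There is $\delta=\delta(m,\sigma,M)\in(0,\sigma]$ such that multiplication by $a$ and the operators $\cM_a^{\pm1}$ are bounded with respect to $\sH^{\pm\delta}$, $\sB^0$ and $[\,\cdot\,]_r$, uniformly in $k$.
\end{lemma}
\begin{proof}
Let $c=1-ma$, so that $0\le c\le1-m^2$. Since $\|f\|_{\sH^\sigma}\simeq\|f\|_{H^\sigma(\Sigma)}+|k|^\sigma\|f\|$, multiplication by $c$ has norm at most $C$ on $\sH^\sigma$. By interpolation, its norm on $\sH^\delta$ is at most $(1-m^2)^{1-\delta/\sigma}C^{\delta/\sigma}$. We choose $\delta$ so that this is at most $1-m^2/2$. By duality the same bound holds on $\sH^{-\delta}$. As $\cP$ is an orthogonal projection in every $\sH^s$, a Neumann series inverts $m\cM_a=I-\cP c$ on $\cP\sH^{\pm\delta}$. Lemma \ref{operators} gives the rest.
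\end{proof}

In particular, $\cS_\varrho w$, $\cS_\beta w$ and $\cL w$ have comparable norms in $\sB^0$ and in $[\,\cdot\,]_r$.

\subsection{Characterization of Besov norms via $\cS_a$}

For $l\in\mathbb Z$, let $\Pi_l=\mathbf 1_{[4^l,4^{l+1})}(\cS_a)$. The sum $\sum_l\|\Pi_lw\|$ is the dyadic form of the semigroup norm $\int_0^\infty\|\cS_ae^{-t\cS_a}w\|\,dt$ of the kind used in \cite{Xu}.

\begin{theorem}\label{character}
For divergence free $w$ and $r\in\{1,\infty\}$,
\[
[w]_r\lesssim\sum_{l\in\mathbb Z}\|\Pi_lw\|_{L^r(L^2)}\lesssim\ell\,[w]_r.
\]
In particular, $\|w\|_{\sB^0}\lesssim\sum_l\|\Pi_lw\|\lesssim\ell\|w\|_{\sB^0}$ if $w$ is independent of time.
\end{theorem}
\begin{proof}
We first show that, for $w\in\cP L^2$ and $s=\pm\delta$,
\begin{equation}\label{powers}
\|(1+\cS_a)^{s/2}w\|\simeq\|w\|_{\sH^s}.
\end{equation}
We have $\|(1+\cS_a)^{1/2}w\|_a^2=\|w\|_a^2+\langle\cL w,w\rangle\simeq\|w\|_{\sH^1}^2$, so interpolation gives the case $s=\delta$. By duality for $\langle\cdot,\cdot\rangle_a$ and by Lemma \ref{elliptic},
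\[
\|(1+\cS_a)^{-\delta/2}w\|_a=\sup_{0\ne\phi\in\cP\sH^\delta}\frac{|\langle\cM_aw,\phi\rangle|}{\|(1+\cS_a)^{\delta/2}\phi\|_a}\simeq\|\cM_aw\|_{\sH^{-\delta}}\simeq\|w\|_{\sH^{-\delta}}.
\]

On the range of $\Pi_l$ we have $1+\cS_a\simeq4^{l^+}$, where $l^+=\max(l,0)$. Using \eqref{powers} with both signs, we get
\[
\|\Delta_j\Pi_lw\|\lesssim2^{-\delta|j-l^+|}\|\Pi_lw\|,\qquad\|\Pi_l\Delta_jw\|\lesssim2^{-\delta|j-l^+|}\|\Delta_jw\|.
\]
Take norms in time and sum over $j$ and $l$. The factor $\ell$ appears because $\cS_a\ge m\mu$, so that $\Pi_l\ne0$ for at most $C\ell$ negative values of $l$.
\end{proof}

\begin{proposition}\label{maxreg}
Let $\cG=\cS_a$, or $\cG=\kappa\cS_a^{-1}$ with any $\kappa>0$. The solution of $w_t+\cG w=g$, $w(0)=w_0$, satisfies, uniformly in $\kappa$,
\[
[w]_\infty+[w_t]_1+[\cG w]_1\lesssim\ell\big(\|w_0\|_{\sB^0}+[g]_1\big).
\]
If $w_0=0$, then also $[w_t]_\infty+[\cG w]_\infty\lesssim\ell\,[g]_\infty$.
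\end{proposition}
\begin{proof}
In both cases $\cG$ commutes with $\Pi_l$, and there is $\gamma_l>0$ such that $\gamma_l\le\cG\le4\gamma_l$ on the range of $\Pi_l$. Hence $\|\cG\Pi_lw\|_a\le4\gamma_l\|\Pi_lw\|_a$ and
\[
\|\Pi_lw(t)\|_a\le e^{-\gamma_lt}\|\Pi_lw_0\|_a+\int_0^te^{-\gamma_l(t-\tau)}\|\Pi_lg(\tau)\|_a\,d\tau.
\]
Apply Young's inequality in time, sum over $l$, and use Theorem \ref{character}. The bounds for $w_t$ follow from the equation.
\end{proof}

For $k\ne0$ we put $\cT=k^2\cS_\beta^{-1}=k^2\cL^{-1}\cM_\beta$. Since $k^2/(\mu+k^2)\le\mu$ and $\cL\ge\mu$, Lemma \ref{elliptic} gives
\begin{equation}\label{Tbound}
[\cT w]_r\lesssim\mu[w]_r\le[\cL w]_r,
\end{equation}
and likewise in $\sB^0$.

\begin{corollary}\label{factored}
Let $k\ne0$. The solution of
\begin{equation}\label{model}
(\partial_t+\cS_\varrho)(\partial_t+\cT)U=g,\qquad(U,U_t)|_{t=0}=(U_0,U_1),
\end{equation}
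satisfies
\begin{equation}\label{M1}
[\cL U,U_t]_\infty+[\cL U_t,U_{tt},k^2U]_1\lesssim\ell^2\big(\|\cL U_0,U_1\|_{\sB^0}+[g]_1\big).
\end{equation}
If $U_0=U_1=0$, then also
\begin{equation}\label{M2}
[\cL U_t,U_{tt}]_\infty\lesssim\ell^2[g]_\infty.
\end{equation}
\end{corollary}
\begin{proof}
The function $V=U_t+\cT U$ solves $V_t+\cS_\varrho V=g$ with $V(0)=U_1+\cT U_0$. Proposition \ref{maxreg} with $\cG=\cS_\varrho$ bounds $[V]_\infty+[V_t,\cL V]_1$. The function $w=\cS_\beta U$ solves
\[
w_t+\cT w=\cS_\beta V,\qquad\text{and}\qquad\cT w=k^2U.
\]
Proposition \ref{maxreg} with $\cG=\cT$ then bounds $[\cL U]_\infty+[\cL U_t,k^2U]_1$. The remaining terms in \eqref{M1} are controlled by $U_t=V-\cT U$, $U_{tt}=V_t-\cT U_t$ and \eqref{Tbound}. For \eqref{M2}, apply the second part of Proposition \ref{maxreg} to $V$ and then to $w$, and use again $U_{tt}=V_t-\cT U_t$.
\end{proof}

\subsection{Energy estimates}

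The following lemma uses only the upper and lower bounds of $\varrho$ and $\beta$.

\begin{lemma}\label{energy}
For $k\ne0$, the solution of \eqref{lin} satisfies
\[
\|\nabla Z_t\|_{L^1(L^2)}+\|kZ\|_{L^2(L^2)}\lesssim\ell\mu^{-1/2}D,\qquad\|\nabla Z\|_{L^\infty(L^2)}\lesssim\mu^{-1/4}D.
\]
\end{lemma}
\begin{proof}
By Duhamel's formula, the contribution of $f$ is an integral over $\tau$ of free solutions that start at time $\tau$ from the data $(0,\cM_\varrho^{-1}\cP f(\tau))$. By Minkowski's inequality it is therefore enough to prove the estimates, with $D$ replaced by $1$, when
\[
f=0,\qquad\|Z_0\|_{\sH^2}+\|Z_1\|+\|\cM_\varrho Z_1\|_*\le1.
\]
Set
\[
e=\|Z_t\|_\varrho^2+k^2\|Z\|_\beta^2,\qquad G=\re\langle Z_t,Z\rangle_\varrho+\tfrac12\|\nabla Z\|^2.
\]
Then $e(0)+|G(0)|\lesssim1$. Testing \eqref{projected} with $Z_t$ and with $Z$ gives
\begin{equation}\label{identities}
e'=-2\|\nabla Z_t\|^2,\qquad G'=\|Z_t\|_\varrho^2-k^2\|Z\|_\beta^2.
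\end{equation}
In particular $e$ is nonincreasing. Since $\mu\|Z_t\|\le\|\nabla Z_t\|$,
\begin{equation}\label{kinetic}
\int_s^\infty\|Z_t\|_\varrho^2\,dt\lesssim\mu^{-2}e(s).
\end{equation}

\emph{Step 1: the integrated equation.} Let $R(t)=\int_0^tZ\,d\tau$ and $F=\cM_\varrho Z_1-\Delta Z_0$. Then $\|F\|+\|F\|_*\lesssim1$ and $\cM_\varrho Z_t-\Delta Z+k^2\cM_\beta R=F$. Testing with $Z$ yields
\[
\|Z(t)\|_\varrho^2+k^2\|R(t)\|_\beta^2+2\int_0^t\|\nabla Z\|^2d\tau=\|Z_0\|_\varrho^2+2\re\langle F,R(t)\rangle.
\]
The last term is at most $Ct+\int_0^t\|\nabla Z\|^2d\tau$. It is also at most $Ck^{-2}+k^2\|R(t)\|_\beta^2$. Hence
\begin{equation}\label{step1}
\|Z(t)\|^2+\int_0^t\|\nabla Z\|^2d\tau\lesssim\min(1+t,\mu^{-2}).
\end{equation}

\emph{Step 2: $e(1/\mu)\lesssim\mu$.} This is clear if $|k|\ge1$. Otherwise let $T=1/|k|$. We have
\[
e=G'+2k^2\|Z\|_\beta^2,\qquad G=\tfrac12\big(\|Z\|_\varrho^2\big)'+\tfrac12\|\nabla Z\|^2.
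\]
By the monotonicity of $e$ and \eqref{step1},
\[
\frac{T^2}2e(T)\le\int_0^T(T-t)e\,dt=\int_0^TG\,dt-TG(0)+2k^2\int_0^T(T-t)\|Z\|_\beta^2\,dt\lesssim T+k^2T^3,
\]
and the right side equals $2T$. This proves the claim. Splitting the time axis at $1/\mu$ and using \eqref{kinetic}, we deduce
\begin{equation}\label{step2}
\int_0^\infty\|Z_t\|_\varrho^2\,dt\lesssim\mu^{-1}e(0)+\mu^{-2}e(1/\mu)\lesssim\mu^{-1}.
\end{equation}

\emph{Step 3: time weights.} We integrate $e=2\|Z_t\|_\varrho^2-G'$ and use $|\langle Z_t,Z\rangle_\varrho|\lesssim\mu^{-1}e$. This gives
\[
\int_s^\infty e\,dt\lesssim\int_s^\infty\|Z_t\|_\varrho^2\,dt+\mu^{-1}e(s)+\|\nabla Z(s)\|^2.
\]
For $s=0$, \eqref{step2} shows that $\int_0^\infty e\,dt\lesssim\mu^{-1}$, which contains the bound for $kZ$. Integrating instead over $s>0$ and using \eqref{kinetic} and \eqref{step1}, we find $\int_0^\infty te\,dt\lesssim\mu^{-3}$. The first identity in \eqref{identities} now implies
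\begin{equation}\label{weights}
\int_0^\infty\|\nabla Z_t\|^2dt\lesssim1,\quad\int_0^\infty t\|\nabla Z_t\|^2dt\lesssim\mu^{-1},\quad\int_0^\infty t^2\|\nabla Z_t\|^2dt\lesssim\mu^{-3}.
\end{equation}

\emph{Step 4: conclusion.} We use the three bounds in \eqref{weights} on $(0,1)$, $(1,\mu^{-2})$ and $(\mu^{-2},\infty)$, respectively. By the Cauchy-Schwarz inequality,
\[
\|\nabla Z_t\|_{L^1(L^2)}\lesssim1+\ell^{1/2}\mu^{-1/2}+\mu\cdot\mu^{-3/2}.
\]
For $t\le1$ we have $\|\nabla Z(t)\|\lesssim1$. For $t\ge1$, \eqref{step1} and \eqref{weights} give
\[
\|\nabla Z(t)\|^2\le\frac2t\int_{t/2}^t\|\nabla Z\|^2d\tau+2\int_{t/2}^t\|\nabla Z\|\|\nabla Z_t\|\,d\tau\lesssim1+t^{1/2}(t\mu)^{-1/2}.
\]
The right side is $O(\mu^{-1/2})$, as required.
\end{proof}

\subsection{Proof of Theorem \ref{linear}}

Suppose first that $k\ne0$. Since $\cL\cT=k^2\cM_\beta$, the first equation of \eqref{projected} can be written as
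\[
\cM_\varrho(\partial_t+\cT)Z_t+\cL(\partial_t+\cT)Z=\cP f+\mu Z_t+\cM_\varrho\cT Z_t.
\]
By the uniqueness of weak solutions, $Z$ is the solution of \eqref{model} with data $(Z_0,Z_1)$ and
\[
g=\cM_\varrho^{-1}\cP f+\cE Z_t,\qquad\text{where}\quad\cE=\mu\cM_\varrho^{-1}+\cT.
\]
By Lemma \ref{elliptic} and \eqref{Tbound},
\begin{equation}\label{Ebound}
[\cE w]_r\lesssim\mu[w]_r\lesssim\mu\|w\|_{L^r(\sH^1)}\lesssim\|\nabla w\|_{L^r(L^2)}.
\end{equation}
Therefore \eqref{M1} and Lemma \ref{energy} give
\begin{equation}\label{L1part}
[\cL Z_t,Z_{tt},k^2Z]_1\lesssim\ell^2\big(D+\|\nabla Z_t\|_{L^1(L^2)}\big)\lesssim\ell^3\mu^{-1/2}D.
\end{equation}

For the $L^\infty$-in-time norms we need a smaller loss, and we use the fact that $\cE Z_t$ is a time derivative. Let $U$ solve \eqref{model} with data $(Z_0,Z_1)$ and $g=\cM_\varrho^{-1}\cP f$. Let $\widetilde U$ solve it with zero data and $g=\cE(Z-Z_0)$. For zero data the solution operator is a convolution in time, so it commutes with $\int_0^t$. Thus $Z=U+\widetilde U_t$. We apply \eqref{M1} to $U$ and \eqref{M2} to $\widetilde U$. With \eqref{Ebound} and Lemma \ref{energy}, this gives
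\begin{equation}\label{Linfpart}
[\cL Z,Z_t]_\infty\lesssim\ell^2\big(D+\|\nabla(Z-Z_0)\|_{L^\infty(L^2)}\big)\lesssim\ell^2\mu^{-1/4}D.
\end{equation}

Next, $\|\nabla\Delta_jZ\|^2\le\|\Delta_jZ\|\|\cL\Delta_jZ\|$. By the Cauchy-Schwarz inequality in $j$,
\[
\|k\nabla Z\|_{L^2(\sB^0)}^2\le[k^2Z]_1\,[\cL Z]_\infty\lesssim\ell^5\mu^{-3/4}D^2.
\]
The other terms of $\sa$ and $\sd$ are covered by \eqref{L1part}, \eqref{Linfpart} and Lemma \ref{energy}, because
\begin{equation}\label{lowhigh}
\|\nabla w\|_{\sB^1}\lesssim\|\nabla w\|+\|\cL w\|_{\sB^0},\qquad\|kw\|_{\sB^1}\lesssim\|kw\|+\|k\nabla w\|_{\sB^0}.
\end{equation}
The pressure is estimated by \eqref{projected} and Lemma \ref{elliptic}.

It remains to treat $k=0$ on the torus. Then $v=Z_t$ solves $v_t+\cG v=\cM_\varrho^{-1}\cP f$ with $\cG=-\cM_\varrho^{-1}\Delta$. The kernel of $\cG$ consists of the constants. By Poincar\'e's inequality the rest of its spectrum is bounded away from $0$. Hence, for some $c=c(m)>0$,
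\[
\|\nabla e^{-t\cG}w\|=\|\cG^{1/2}e^{-t\cG}w\|_\varrho\lesssim t^{-1/2}e^{-ct}\|w\|,
\]
and so $\|\nabla v\|_{L^1(L^2)}\lesssim D$. Let $\bar v=\int\varrho v/\int\varrho$ and $w=v-\bar v$. Then $\bar v_t=\int f/\int\varrho$, $[w]_1\lesssim\|\nabla v\|_{L^1(L^2)}$, and
\[
w_t+\cS_\varrho w=\cM_\varrho^{-1}(\cP f+w)-\bar v_t.
\]
Proposition \ref{maxreg} and \eqref{lowhigh} give $[v]_\infty+[v_t]_1+\|\nabla v\|_{L^1(\sB^1)}\lesssim D$. We conclude by $\nabla Z=\nabla Z_0+\int_0^t\nabla v\,d\tau$ and \eqref{projected}.
\qed

\section{Global well-posedness}\label{secwp}

Let $T\in(0,\infty]$. To a real vector field $Y$ and a real gradient field $\nabla\bP$ on $(0,T)\times\Omega$ we attach the functions
\[
\sa(k)=\sa\big(\widehat Y(k)\big),\qquad\sd(k)=\sd\big(\widehat Y(k),\widehat{\nabla\bP}(k)\big),
\]
where the time norms are taken over $(0,T)$. We let $E(T)$ be the Banach space of pairs for which
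\begin{equation}\label{ET}
\|(Y,\nabla\bP)\|_{E(T)}=\|\sa\|_{L^1\cap L^{5/2}(dk)}+\|\sd\|_{L^1\cap L^{5/3}(dk)}<\infty.
\end{equation}
On the torus we add $|\int Y(0)\,dy|$ to this norm. On $\R^3$, \eqref{GN} and \eqref{Bernstein} give
\begin{equation}\label{Ybound}
\|\widehat Y(t,k)\|_{L^\infty}\lesssim\|\widehat Y(t,k)\|_{L^{100}}+\|\nabla\widehat Y(t,k)\|_{L^\infty}\lesssim\mu^{-1/50}\|\nabla\widehat Y(t,k)\|_{\sB^1}.
\end{equation}
Since $\mu^{-1/50}\sa\in L^1(dk)$, $Y$ is a well-defined bounded function. In both geometries, \eqref{Bernstein} and Plancherel's theorem give
\begin{equation}\label{embedding}
\|\nabla Y_t\|_{L^1(L^\infty(\Omega))}+\|\nabla Y\|_{L^\infty(L^2\cap L^\infty(\Omega))}+\|Y_t\|_{L^\infty(L^2(\Omega))}\lesssim\|(Y,\nabla\bP)\|_{E(T)},
\end{equation}
and $\nabla Y$ and $\nabla Y_t$ are continuous in space.

We collect the nonlinear terms of \eqref{Lag} in
\begin{gather*}
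H=\nabla Y_t\,(\sA\sA^T-I),\qquad h=(I-\sA^T)\nabla\bP,\\
g=1+\divg Y-\det(I+\nabla Y),\qquad W=\nabla\Delta^{-1}g.
\end{gather*}
The entries of $I-\sA$ and $\sA\sA^T-I$ are polynomials in $\nabla Y$ without constant term, and $g$ has only terms of degree two and three. On the torus $g$ has mean zero. Hence in both geometries the constraint $\det(I+\nabla Y)=1$ is equivalent to $\cQ Y=W$.

As in \cite{DM,Xu}, we use the Piola identity $\divg\sA^T=0$ to write the derivatives of $g$ in divergence form. For $\partial\in\{\partial_t,\partial_3\}$,
\[
\partial g=\mathrm{Tr}\big((I-\sA)\nabla\partial Y\big)=\divg\big((I-\sA)\partial Y\big).
\]
Consequently
\begin{equation}\label{Wderiv}
\partial W=\cQ\big((I-\sA)\partial Y\big),\qquad\partial^2W=\cQ G_\partial,\quad G_\partial:=(I-\sA)\partial^2Y-(\partial\sA)\partial Y.
\end{equation}

\begin{lemma}\label{nonlinear}
Let $\|(Y,\nabla\bP)\|_{E(T)}\le r\le1$, and put
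\[
n(k)=\|\widehat H,\widehat{g_t}\|_{L^1(\sB^1)}+\|\widehat h,\widehat{G_{\partial_t}},\widehat{G_{\partial_3}}\|_{L^1(\sB^0\cap L^1(\Sigma))}.
\]
Then
\[
\|n\|_{L^1\cap L^\infty(dk)}+\|(W,0)\|_{E(T)}\lesssim r^2.
\]
For the differences of the terms built on two such pairs, the same estimate holds with $r^2$ replaced by $r$ times the distance of the pairs in $E(T)$.
\end{lemma}
\begin{proof}
Products on $\Omega$ become convolutions in $k$, and we estimate them by Lemma \ref{product}. The quadratic terms of $H$ and $g_t$ have the form $\nabla Y\,\nabla Y_t$, which lies in $L^\infty(\sB^1)\cdot L^1(\sB^1)$. Those of $h$, $G_{\partial_t}$ and $G_{\partial_3}$ have the forms
\begin{alignat*}{2}
&\nabla Y\,\nabla\bP,\quad\nabla Y\,Y_{tt},\quad\nabla Y\,\partial_3^2Y&\qquad&\text{in }L^\infty(\sB^1)\cdot L^1(\sB^0),\\
&Y_t\,\nabla Y_t&&\text{in }L^\infty(\sB^0)\cdot L^1(\sB^1),\\
&\partial_3\nabla Y\,\partial_3Y&&\text{in }L^2(\sB^0)\cdot L^2(\sB^1).
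\end{alignat*}
In each product the first factor is controlled by $\sa$ and the second by $\sd$. So each contributes at most $C\,\sa*\sd$ to $n$. As $5/2$ and $5/3$ are conjugate exponents,
\[
\|\sa*\sd\|_{L^1\cap L^\infty}\lesssim r^2.
\]
The higher order terms contain further factors $\nabla Y$. Each of them adds a convolution with $C\sa$, and $\|\sa\|_{L^1}\le1$.

We turn to $W$. The norms of $\nabla W_t$, $W_{tt}$ and $\partial_3^2W$ that appear in $\sd$ are bounded by $Cn$. By \eqref{Wderiv}, the quadratic part of $\partial_3W$ is bounded in $L^2(\sB^1)$ by $C\,\sa*\sd$. Similarly, the quadratic parts of $\nabla W$ in $L^\infty(\sB^1)$, of $W_t$ in $L^\infty(\sB^0)$ and of $\partial_3\nabla W$ in $L^2(\sB^0)$ are bounded by $C\,\sa*\sa$, and $\|\sa*\sa\|_{L^1\cap L^{5/2}}\lesssim r^2$. Higher order terms are treated as before. All these expressions are sums of multilinear terms, which gives the estimate for differences.
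\end{proof}

\begin{theorem}\label{lagthm}
Under the assumptions of Theorem \ref{main}, system \eqref{Lag} has a solution with $\|(Y,\nabla\bP)\|_{E(\infty)}\lesssim\varepsilon$. For every $T>0$, it is the only solution in $E(T)$.
\end{theorem}
\begin{proof}
Given $(Y,\nabla\bP)\in E(T)$ with norm at most $r\le1$, we set
\[
f=\divg(H+\nabla W_t)+h-\varrho W_{tt}+\beta\partial_3^2W,
\]
extended by zero for $t>T$. Let $(Z,\nabla\pi)$ be the solution, for each $k$, of \eqref{lin} with source $\widehat f(k)$ and data $(\cP\widehat Y_0(k),\cP\widehat v_0(k))$. We define
\[
\mathcal N(Y,\nabla\bP)=(Z+W,\nabla\pi).
\]

We have $\|\divg F\|_{\sB^0}+\|\divg F\|_*\lesssim\|F\|_{\sB^1}$. Together with \eqref{Wderiv} and Lemmas \ref{star} and \ref{elliptic}, this shows that the quantity $D$ in Theorem \ref{linear} satisfies
\[
D(k)\lesssim\mu^{-1/50}\big(n_0(k)+n(k)\big).
\]
By Lemmas \ref{datalemma} and \ref{nonlinear}, $\|n_0+n\|_{L^1\cap L^\infty}\lesssim\varepsilon+r^2$. Since
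\[
\frac38+\frac1{50}<\frac25\qquad\text{and}\qquad\frac12+\frac1{50}<\frac35,
\]
the functions $\ell^3\mu^{-3/8-1/50}$ and $\ell^3\mu^{-1/2-1/50}$ belong to $L^{5/2}$ and $L^{5/3}$ on $\{|k|\le1\}$, respectively. They equal $1$ elsewhere. Theorem \ref{linear} and Lemma \ref{nonlinear} therefore give
\begin{equation}\label{selfmap}
\|\mathcal N(Y,\nabla\bP)\|_{E(T)}\le C_1(\varepsilon+r^2).
\end{equation}
In the same way, $\mathcal N$ has Lipschitz constant at most $C_1r$ on the ball of radius $r$. Here $C_1\ge1$ does not depend on $T$. If $4C_1^2\varepsilon_0<1$, then $\mathcal N$ is a contraction of the ball of radius $r_0=2C_1\varepsilon$ into itself.

Let $(Y,\nabla\bP)$ be the fixed point for $T=\infty$. Then $\cP Y=Z$ and $\cQ Y=W$, so the two equations of \eqref{Lag} hold. We check the initial conditions. Because $\det\nabla X_0=1$, both $Y(0)$ and $Y_0$ solve
\[
U=\cP Y_0+\nabla\Delta^{-1}g(U).
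\]
By Lemma \ref{product}, the right side is a contraction for the seminorm $\int\|\nabla\widehat U\|_{\sB^1}dk$ on the set where this seminorm is $O(\varepsilon)$, after decreasing $\varepsilon_0$. So $\nabla Y(0)=\nabla Y_0$, and then $Y(0)=Y_0$. Next, $\divg u_0=0$ means $\divg(\sA(0)v_0)=0$. Hence, by \eqref{Wderiv}, both $Y_t(0)$ and $v_0$ solve
\[
v=\cP v_0+\cQ\big((I-\sA(0))v\big).
\]
The right side is a contraction in $L^2(\Omega)$, so $Y_t(0)=v_0$.

Finally, any solution of \eqref{Lag} in $E(T)$ is a fixed point of $\mathcal N$ on each $(0,T')$ with $T'\le T$. Let $r(T')$ be its norm in $E(T')$. For almost every $k$, $\nabla\widehat Y$ and $\widehat Y_t$ are continuous in time with values in $\sB^1$ and $\sB^0$. By dominated convergence, $r(T')$ is continuous. Moreover $r(0+)\le C_1\varepsilon$ by Lemma \ref{datalemma}, if $C_1$ was chosen large enough. Since $C_1(\varepsilon+r_0^2)<r_0$, \eqref{selfmap} shows that $r(T')$ never reaches $r_0$. The solution thus lies in the ball where $\mathcal N$ is a contraction, and uniqueness follows.
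\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Existence and uniqueness follow from Theorem \ref{lagthm} and Appendix \ref{app}. Since $(\nabla u)\circ X=\nabla Y_t\,\sA$ and $X(t)$ preserves volume, \eqref{mainest} follows from \eqref{embedding}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{closed}]
Here ``small'' means tending to zero with the size of the perturbation. Let $\Psi_s$ be the flow of $B_0$ in $\R^3$. Define $\tau(y_h)$ by $\Psi_{2\pi\tau(y_h)}(y_h,0)=(y_h,2\pi)$, and set
\[
\widetilde X(y)=\Psi_{\tau(y_h)y_3}(y_h,0).
\]
Because the field lines are closed, $\widetilde X-\id$ is periodic. For $B_0=be_3$ we would have $\tau=1/b$ and $\widetilde X=\id$. So $\tau-1/b$ and $\widetilde X-\id$ are small in $C^4$. As $\Psi_s$ preserves volume,
\[
\partial_3\widetilde X=\tau\,B_0\circ\widetilde X,\qquad\det\nabla\widetilde X=\tau(y_h)B_{0,3}(y_h,0)=:J(y_h).
\]
The function $J$ has mean $1$, and $J-1$ is small in $C^4$.

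We remove $J$ by Moser's method \cite{Moser}. Solve $\Delta_h\phi=1-J$ on $\T^2$, and let $\theta$ be the time-one map of the vector field $\nabla_h\phi/(1+s(J-1))$, $0\le s\le1$. Then $(J\circ\theta)\det\nabla_h\theta=1$, and $\theta-\id$ is small in $C^3$. The map $X_0(y)=\widetilde X(\theta(y_h),y_3)$ satisfies \eqref{data} with $\varrho=1$ and the profile $\tilde b=1/(\tau\circ\theta)$. Furthermore, $Y_0$ is small in $C^3\subset B_{2,1}^{5/2}$, and $u_0\circ X_0$ is small in $H^1\subset B_{2,1}^{1/2}$. As $\tilde b$ is close to $b$ in $C^1$, it satisfies \eqref{hyp} with constants depending only on $b$. Hence \eqref{small} holds.
\end{proof}

\section{Long-time asymptotics}\label{seclong}

\begin{proof}[Proof of Theorem \ref{asymptotics}]
Fix $k$ with $\sa(k)+\sd(k)<\infty$. Since $\nabla\widehat Y_t\in L^1(\sB^1)$ and $\widehat Y_{tt}\in L^1(\sB^0)$, the functions $\nabla\widehat Y(t,k)$ and $\widehat Y_t(t,k)$ converge as $t\to\infty$, in $\sB^1$ and $\sB^0$ respectively. If $k\ne0$, then $\widehat Y$ and $\widehat Y_t$ belong to $L^1(L^2)$, so both limits are zero.

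Let $\Omega=\R^3$. The function $\sa\in L^1\cap L^2(dk)$ dominates both quantities. By dominated convergence, \eqref{Bernstein}, \eqref{Ybound} and Plancherel's theorem,
\[
\|Y(t)\|_{L^\infty}+\|\nabla Y(t)\|_{L^2\cap L^\infty}+\|Y_t(t)\|_{L^2}\to0.
\]
This is \eqref{limit} with $X_\infty=\id$, because $B\circ X-be_3=b\,\partial_3Y$.

Let $\Omega=\T^3$. The same argument shows that $\nabla Y(t)$ converges uniformly and that $\partial_3Y(t)\to0$ uniformly. It also shows that $Y_t(t)$ converges in $L^2$. The limit is a constant, since $\nabla Y_t\in L^1(L^\infty)$. Integrating \eqref{Lag} over $\T^3$ and using the Piola identity, we get
\[
\int\varrho Y_t\,dy=\int\rho_0u_0\,dx=0.
\]
So this constant is zero, and $\int\varrho Y\,dy$ does not depend on time. It follows that $Y(t)$ converges in $C^1$ to a function of $y_h$ alone. This proves \eqref{limit} with $X_\infty$ of the stated form, and $\det\nabla_h\Phi=\det\nabla X_\infty=1$. Finally, the volume-preserving maps $X(t)^{-1}$ converge uniformly to $X_\infty^{-1}$. Approximating $\varrho$ and $b$ in $L^2$ by continuous functions, we obtain the convergence of $(\rho,B)(t)$.
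\end{proof}

\appendix

\section{Equivalence between Eulerian and Lagrangian formulations}\label{app}

Let $X=\id+Y$ be a family of volume-preserving $C^1$ diffeomorphisms with $(Y,\nabla\bP)\in E(T)$, $T<\infty$. Define
\begin{equation}\label{dictionary}
(\rho,u,B,P)\circ X=(\varrho,Y_t,b\,\partial_3X,\bP).
\end{equation}
Then $(\nabla X)^{-1}=\sA$ and $u\in L^1((0,T);C_b^1)\cap L^\infty((0,T);L^2)$. For a test function $\phi$, let $\varphi(t,y)=\phi(t,X(t,y))$. The chain rule gives
\[
(\partial_t\phi+u\cdot\nabla\phi)\circ X=\partial_t\varphi,\qquad(B\cdot\nabla\phi)\circ X=b\,\partial_3\varphi,\qquad(\nabla\phi)\circ X=\sA^T\nabla\varphi
\]
for scalar $\phi$. By mollification, the weak formulations on both sides admit compactly supported test functions with $\nabla\phi\in L^\infty$ and $\partial_t\phi\in L^1(L^\infty)$. This class is preserved by $X$ and $X^{-1}$. Since $b$ does not depend on $y_3$, the distributions
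\[
\partial_tF+\divg(Fu),\qquad\divg(FB),\qquad\Delta u,\qquad\nabla P
\]
correspond, for each $F$ among $1$, $\rho$ and the components of $u$, $\rho u$ and $B$, to
\[
\partial_t(F\circ X),\qquad b\,\partial_3(F\circ X),\qquad\divg(\nabla Y_t\,\sA\sA^T),\qquad\sA^T\nabla\bP.
\]
The choice $F=1$ gives $\divg u=\divg B=0$. The continuity and induction equations become the identities $\partial_t\varrho=0$ and $\partial_t(b\,\partial_3X)=b\,\partial_3Y_t$. The momentum equation becomes the first equation of \eqref{Lag}.

\medskip
\noindent\fbox{From Lagrangian to Eulerian formulation.}
For the solution in Theorem \ref{lagthm}, \eqref{embedding} gives $\|\nabla Y(t)\|_{L^\infty}\le1/2$ if $\varepsilon_0$ is small. So $X(t)$ is a volume-preserving $C^1$ diffeomorphism. By the preceding discussion and \eqref{data}, formula \eqref{dictionary} defines a global strong solution of \eqref{MHD}.

\medskip
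\noindent\fbox{From Eulerian to Lagrangian formulation.}
Let $(\rho,u,B,\nabla P)$ be a strong solution. Since $u\in L^1((0,T);C_b^1)$ is divergence free, the solution $X$ of \eqref{flow} is a family of volume-preserving $C^1$ diffeomorphisms. The first formula of the chain rule above, together with $\divg B=0$, turns the continuity and induction equations into
\[
\partial_t(\rho\circ X)=0,\qquad\partial_t(B\circ X)=\big((\nabla u)\circ X\big)(B\circ X).
\]
The field $b\,\partial_3X$ solves the same linear ODE as $B\circ X$. By \eqref{data}, it has the same initial value. Thus \eqref{dictionary} holds, and $(Y,\nabla\bP)\in E(T)$ solves \eqref{Lag}.

\begin{thebibliography}{99}

\bibitem{AZ} H. Abidi, P. Zhang, On the global solution of a 3-D MHD system with initial data near equilibrium, \emph{Comm. Pure Appl. Math.} \textbf{70} (2017), 1509--1561.

\bibitem{Ball} J. M. Ball, Strongly continuous semigroups, weak solutions, and the variation of constants formula, \emph{Proc. Amer. Math. Soc.} \textbf{63} (1977), 370--373.

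\bibitem{BFV} R. Beekie, S. Friedlander, V. Vicol, On Moffatt's magnetic relaxation equations, \emph{Comm. Math. Phys.} \textbf{390} (2022), 1311--1339.

\bibitem{BFKK} I. B. Bernstein, E. A. Frieman, M. D. Kruskal, R. M. Kulsrud, An energy principle for hydromagnetic stability problems, \emph{Proc. Roy. Soc. London Ser. A} \textbf{244} (1958), 17--40.

\bibitem{BGL} A. Bonito, J.-L. Guermond, F. Luddens, Regularity of the Maxwell equations in heterogeneous media and Lipschitz domains, \emph{J. Math. Anal. Appl.} \textbf{408} (2013), 498--512.

\bibitem{CMRR} J.-Y. Chemin, D. S. McCormick, J. C. Robinson, J. L. Rodrigo, Local existence for the non-resistive MHD equations in Besov spaces, \emph{Adv. Math.} \textbf{286} (2016), 1--31.

\bibitem{CZZ} W. Chen, Z. Zhang, J. Zhou, Global well-posedness for the 3-D MHD equations with partial diffusion in the periodic domain, \emph{Sci. China Math.} \textbf{65} (2022), 309--318.

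\bibitem{DHMT} R. Danchin, M. Hieber, P. B. Mucha, P. Tolksdorf, Free boundary problems via Da Prato-Grisvard theory, arXiv:2011.07918.

\bibitem{DM} R. Danchin, P. B. Mucha, A Lagrangian approach for the incompressible Navier-Stokes equations with variable density, \emph{Comm. Pure Appl. Math.} \textbf{65} (2012), 1458--1480.

\bibitem{DPG} G. Da Prato, P. Grisvard, Sommes d'op\'erateurs lin\'eaires et \'equations diff\'erentielles op\'erationnelles, \emph{J. Math. Pures Appl.} \textbf{54} (1975), 305--387.

\bibitem{DZ} W. Deng, P. Zhang, Large time behavior of solutions to 3-D MHD system with initial data near equilibrium, \emph{Arch. Ration. Mech. Anal.} \textbf{230} (2018), 1017--1102.

\bibitem{FMRR} C. L. Fefferman, D. S. McCormick, J. C. Robinson, J. L. Rodrigo, Higher order commutator estimates and local existence for the non-resistive MHD equations and related models, \emph{J. Funct. Anal.} \textbf{267} (2014), 1035--1056.

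\bibitem{Haspot} B. Haspot, Existence of global strong solutions in critical spaces for barotropic viscous fluids, \emph{Arch. Ration. Mech. Anal.} \textbf{202} (2011), 427--460.

\bibitem{JJ} F. Jiang, S. Jiang, On the dynamical stability and instability of Parker problem, \emph{Phys. D} \textbf{391} (2019), 17--51.

\bibitem{Jochmann} F. Jochmann, An $H^s$-regularity result for the gradient of solutions to elliptic equations with mixed boundary conditions, \emph{J. Math. Anal. Appl.} \textbf{238} (1999), 429--450.

\bibitem{LXZ} F. Lin, L. Xu, P. Zhang, Global small solutions of 2-D incompressible MHD system, \emph{J. Differential Equations} \textbf{259} (2015), 5440--5485.

\bibitem{LM} J.-L. Lions, E. Magenes, \emph{Non-homogeneous boundary value problems and applications, Vol. I}, Springer, 1972.

\bibitem{Moffatt} H. K. Moffatt, Magnetostatic equilibria and analogous Euler flows of arbitrarily complex topology. Part 1. Fundamentals, \emph{J. Fluid Mech.} \textbf{159} (1985), 359--378.

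\bibitem{MN} S. Mohammadkhani, H. Q. Nguyen, On Moffatt's magnetic relaxation for 2D and 2.5D flows, preprint, 2025.

\bibitem{Moser} J. Moser, On the volume elements on a manifold, \emph{Trans. Amer. Math. Soc.} \textbf{120} (1965), 286--294.

\bibitem{PZZ} R. Pan, Y. Zhou, Y. Zhu, Global classical solutions of three dimensional viscous MHD system without magnetic diffusion on periodic boxes, \emph{Arch. Ration. Mech. Anal.} \textbf{227} (2018), 637--662.

\bibitem{Pazy} A. Pazy, \emph{Semigroups of linear operators and applications to partial differential equations}, Springer, 1983.

\bibitem{RWXZ} X. Ren, J. Wu, Z. Xiang, Z. Zhang, Global existence and decay of smooth solution for the 2-D MHD equations without magnetic diffusion, \emph{J. Funct. Anal.} \textbf{267} (2014), 503--541.

\bibitem{Strichartz} R. S. Strichartz, Multipliers on fractional Sobolev spaces, \emph{J. Math. Mech.} \textbf{16} (1967), 1031--1060.

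\bibitem{SWZ} Y. Sun, W. Wang, Z. Zhang, Nonlinear stability of the current-vortex sheet to the incompressible MHD equations, \emph{Comm. Pure Appl. Math.} \textbf{71} (2018), 356--403.

\bibitem{TW} Z. Tan, Y. Wang, Global well-posedness of an initial-boundary value problem for viscous non-resistive MHD systems, \emph{SIAM J. Math. Anal.} \textbf{50} (2018), 1432--1470.

\bibitem{Triebel} H. Triebel, \emph{Theory of function spaces}, Birkh\"auser, 1983.

\bibitem{Wang} Y. Wang, Sharp nonlinear stability criterion of viscous non-resistive MHD internal waves in 3D, \emph{Arch. Ration. Mech. Anal.} \textbf{231} (2019), 1675--1743.

\bibitem{Xu} H. Xu, Maximal $L^1$ regularity for solutions to inhomogeneous incompressible Navier-Stokes equations, arXiv:2103.11513.

\bibitem{XZ} L. Xu, P. Zhang, Global small solutions to three-dimensional incompressible magnetohydrodynamical system, \emph{SIAM J. Math. Anal.} \textbf{47} (2015), 26--65.

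\end{thebibliography}
\end{document}
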